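\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{lemAone}{Lemma A.1}
\newtheorem*{lemAtwo}{Lemma A.2}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\db}{\bar\partial}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title{Determining a H\"older continuous metric in the plane from waves observed over a finite time interval}
\author{Claude}
\date{Autonomous unpublished manuscript}
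\maketitle

\begin{abstract}
We prove that the response operator of the wave equation on a planar domain, known over a finite time interval, determines a piecewise H\"older continuous travel time metric up to an isometry fixing the boundary. Every positive H\"older exponent is allowed, the observation time depends only on a priori bounds, and nothing is assumed about geodesics. In particular, a H\"older continuous wave speed is uniquely determined. This regularity is too low for the unique continuation theorem behind the boundary control method. We use instead the idea of the time domain enclosure method: inputs that make the outer boundary transparent, and a truncated Laplace transform with a large real parameter. A maximum principle in the spectral parameter turns the resulting asymptotic information into exact uniqueness.

\noindent AMS: 35R30, 35L05, 30C62

\noindent KEY WORDS: enclosure method, wave equation, Gel'fand's inverse problem, finite observation time, H\"older coefficients, Beltrami equation.
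\end{abstract}

\section{Introduction}

Ikehata's enclosure method in \cite{Ik} rests on two observations. If the Neumann data on the surface of a body are taken from a solution defined in a larger region, the surface becomes transparent. Moreover, stopping a Laplace transform at time $T$ causes an error of order $e^{-\tau T}$, so exponential rates that are not too large compared with $T$ survive as $\tau\to\infty$. In \cite{Ik} this gives the distance from a ball to an obstacle. Here we apply it to another question: how little regularity is needed to determine the whole medium in finite time?

Let $0<\alpha<1$, and let $\Omega\subset\R^2$ be a bounded domain with $C^{1,\alpha}$ boundary and outer unit normal $\nu$. Let $\rho$ be a measurable function and $\gamma$ a measurable real symmetric matrix on $\Omega$ with
\begin{equation}
K^{-1}\le\rho\le K,\qquad K^{-1}\Id\le\gamma\le K\,\Id .\tag{1.1}
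\end{equation}
Let $u=u_f$ solve
\begin{equation}
\begin{cases}
\rho\,\partial_t^2u-\nabla\cdot\gamma\nabla u=0&\text{in }\Omega\times\,]0,T[,\\
u(\cdot,0)=\partial_tu(\cdot,0)=0&\text{in }\Omega,\\
\gamma\nabla u\cdot\nu=f&\text{on }\partial\Omega\times\,]0,T[.
\end{cases}\tag{1.2}
\end{equation}
The \emph{response operator} is $\Lambda^Tf=u_f|_{\partial\Omega\times]0,T[}$, and the \emph{travel time metric} is
\[
g=\rho\,\gamma^{-1}.
\]

\noindent{\bf Problem.} Suppose that $g$ is only known to be H\"older continuous. Is there a finite $T$, depending only on a priori bounds, for which $\Lambda^T$ determines $g$?

\medskip
We need only the inputs
\begin{equation}
f(x,t)=t^2\psi(x),\qquad \psi\in H^{-1/2}(\partial\Omega).\tag{1.3}
\end{equation}
To solve (1.2) for them, let $\tilde\psi\in H^1(\Omega)$ solve $\nabla\cdot\gamma\nabla\tilde\psi=\rho\tilde\psi$ with flux $\psi$. Then $u-t^2\tilde\psi$ has to solve the homogeneous Neumann problem with source $(t^2-2)\rho\tilde\psi$. By the variational theory \cite{DL} there is a unique weak solution, and
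\begin{equation}
\|u_f\|_{C([0,T];H^1(\Omega))}+\|\partial_tu_f\|_{C([0,T];L^2(\Omega))}\le C_T\|\psi\|_{H^{-1/2}(\partial\Omega)}.\tag{1.4}
\end{equation}

We also allow $g$ to jump. A \emph{partition} $\cP$ is a finite family of disjoint domains $\Omega_1,\dots,\Omega_N\subset\Omega$ with $C^{1,\alpha}$ boundaries whose closures cover $\overline\Omega$. The choice $\cP=\{\Omega\}$ means that there are no jumps. Let $\mathcal A(\cP,\alpha,K,M)$ be the set of pairs $(\rho,\gamma)$ satisfying (1.1) and
\[
\|g\|_{C^\alpha(\Omega_n)}\le M,\qquad n=1,\dots,N .
\]
Only the quotient $g$ has to be piecewise H\"older continuous. The coefficients $\rho$ and $\gamma$ themselves may be discontinuous everywhere.

Our main result answers the problem affirmatively.

\begin{theorem}
There are finite numbers $T_0(\cP,\alpha,K,M)$ with the following property. For $j=1,2$ let $\cP_j$ be a partition of $\Omega$, let $(\rho_j,\gamma_j)\in\mathcal A(\cP_j,\alpha,K,M)$, and let
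\begin{equation}
T>\max_{j=1,2}T_0(\cP_j,\alpha,K,M).\tag{1.5}
\end{equation}
Assume that
\begin{equation}
\Lambda_1^Tf=\Lambda_2^Tf\quad\text{for all $f$ of the form {\rm(1.3)}}.\tag{1.6}
\end{equation}
Then there is a bi-Lipschitz homeomorphism $\Psi$ of $\overline\Omega$, equal to the identity on $\partial\Omega$, such that $g_1=\Psi^*g_2$ almost everywhere.
\end{theorem}

The map $\Psi$ cannot be dispensed with, because such a change of variables preserves the response operator. The two media need not have the same interfaces. There is no smallness, convexity or non-trapping assumption. On the other hand, we do not claim that $T_0$ is optimal, and unlike \cite{Ik} we use infinitely many inputs.

For the classical models the metric determines the equation, so the theorem gives full uniqueness. We begin with isotropic media.

\begin{corollary}
Let $(\rho_j,\gamma_j)\in\mathcal A(\cP_j,\alpha,K,M)$ with $\gamma_j$ scalar, and put $c_j=(\gamma_j/\rho_j)^{1/2}$. There is a constant $C_*=C_*(\cP_1,\cP_2,\alpha,K)$ such that {\rm(1.6)} with $T>C_*(1+M^{1/2})$ implies $c_1=c_2$. In particular, the coefficient of each of the operators $c^{-2}\partial_t^2-\Delta$ and $\partial_t^2-\nabla\cdot c^2\nabla$ is uniquely determined in finite time.
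\end{corollary}

The operator $\partial_t^2-\Delta_g$ corresponds to $\rho=(\det g)^{1/2}$ and $\gamma=(\det g)^{1/2}g^{-1}$. The next statement solves the finite time version of Gel'fand's inverse problem for H\"older metrics on planar domains.

\begin{corollary}
For every $M\ge1$ there is $T=T(\Omega,\alpha,M)<\infty$ with the following property. If two Riemannian metrics satisfy $g_j\ge M^{-1}\Id$ and $\|g_j\|_{C^\alpha(\Omega)}\le M$, and the operators $\partial_t^2-\Delta_{g_j}$ satisfy {\rm(1.6)}, then the metrics are isometric by a map fixing $\partial\Omega$. Their response operators then agree for all times.
\end{corollary}

\subsection{Comparison with earlier results and methods}

For smooth coefficients the problem was solved by the boundary control method of Belishev and Belishev--Kurylev, in all dimensions and in optimal time; see \cite{BK,Be,KKL}. There are extensions to metrics in the Zygmund class $C_*^2$ \cite{AKKLT}, to Riemannian polyhedra \cite{KK}, to piecewise smooth speeds \cite{CHKU}, and to certain metric measure spaces with a lower Ricci bound \cite{HL}. Several of these start from spectral or equivalent data, which corresponds to $T=\infty$.

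In finite time the method depends on Tataru's unique continuation theorem \cite{Ta}, which uses one derivative of the principal coefficients. For H\"older coefficients, unique continuation can fail already for elliptic equations in three variables \cite{Pl}. Methods based on geometrical optics, such as \cite{SU}, need more smoothness together with assumptions on geodesics.

For $T=\infty$ the Laplace transform is exact. One may then let $\tau\to0$ and reach Calder\'on's problem, which is solved in the plane for bounded measurable conductivities \cite{AP,ALP}. For finite $T$ this route is closed, since at bounded $\tau$ the error $e^{-\tau T}$ does not tend to zero. As far as we know, Theorem 1.1 is the first finite time uniqueness theorem in more than one space dimension for general $C^\alpha$ principal coefficients with $\alpha<1$. This is so even for $c^{-2}\partial_t^2-\Delta$.

Besides \cite{Ik}, we borrow the following ideas.

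\begin{itemize}
\item Kenig, Silvestre and Wang \cite{KSW} divide by a positive solution and pass to a first order system, in their work on Landis' conjecture. This is why a potential of size $\tau^2$ costs only $e^{C\tau}$.
\item The $\db$-equation in the spectral parameter is classical in inverse scattering; see \cite{BU} and its references. Its use for measurable coefficients, the bound on its coefficient by Schwarz's lemma, and the comparison of two media by a topological argument in the spectral plane are due to Astala and P\"aiv\"arinta \cite{AP}.
\item Assainova, Klein, McLaughlin and Miller \cite{AKMM} solve a complex eikonal equation for large spectral parameter, in the Wiener algebra, for the semiclassical Davey--Stewartson II equation. Lemma A.1 is a H\"older version of this, based on the estimates of Mateu, Orobitg and Verdera \cite{MOV}.
\end{itemize}

The argument of \cite{AP} needs exact data on the whole spectral plane. Finite time gives only approximate data, on a disc whose radius is of order $\tau$. Two new steps fill this gap. One is a logarithmic asymptotic formula valid for rough coefficients (Proposition 2.4). The other joins a maximum principle inside the disc to one outside it (Section 2.5).

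\section{Proof of Theorem 1.1 and Corollaries}

We assume (1.6) throughout and identify $\R^2$ with $\C$. After a translation, and a dilation of $x$ and $t$ by the same factor, we may suppose that $\overline\Omega\subset\{|z|<1/2\}$. Put
\[
\D=\{|z|<1\},\qquad G=\{3/4<|z|<1\}.
\]
Extend the coefficients by $\gamma_j=\Id$ and $\rho_j=0$ outside $\Omega$, and set
\[
L_j=\nabla\cdot\gamma_j\nabla-\tau^2\rho_j .
\]
The index $j$ is dropped when only one medium is involved.

Let $A\ge1$ be the larger of the two numbers which Lemma A.1 in the Appendix attaches to the two classes. The letter $C$ denotes constants that depend \emph{only on $K$}. We write
\[
\cE=e^{(CA-T)\tau},
\]
where $C$ may increase from line to line. Estimates are asserted for all sufficiently large $\tau$. Thus $\cE$ absorbs powers of $\tau$, constants independent of $\tau$, and factors $e^{CA\tau}$.

\subsection{Making the outer boundary transparent}

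The measurements enter the proof only through the following statement.

\begin{proposition}
Let $u_1,u_2\in H^1(\D)$ satisfy $L_ju_j=0$ in $\D$ and $u_1-u_2\in H_0^1(\D)$. Then
\begin{equation}
\|u_1-u_2\|_{H^1(\D\setminus\overline\Omega)}\le\cE\,\|u_1\|_{H^1(\D)}.\tag{2.1}
\end{equation}
\end{proposition}

\begin{proof}
Let $\|u_1\|_{H^1(\D)}=1$, and write $\mathfrak a_j(v,\eta)=\int_\Omega(\gamma_j\nabla v\cdot\nabla\eta+\tau^2\rho_jv\eta)\,dx$. We take as $\psi$ the flux of $u_1$ through $\partial\Omega$, that is, $\langle\psi,\eta\rangle=\mathfrak a_1(u_1,\eta)$. Its norm in $H^{-1/2}(\partial\Omega)$ is $O(\tau^2)$. Let $v_j\in H^1(\Omega)$ solve $\mathfrak a_j(v_j,\eta)=\langle\psi,\eta\rangle$ for all $\eta\in H^1(\Omega)$. Then $v_1=u_1|_\Omega$.

Let $y_j$ be the solution of (1.2) in the $j$th medium with $f=t^2\psi$, and put
\[
\hat y_j=\int_0^Te^{-\tau t}y_j\,dt,\qquad \vartheta(\tau)=\int_0^Te^{-\tau t}t^2\,dt\sim2\tau^{-3}.
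\]
Two integrations by parts in $t$ give
\[
\mathfrak a_j(\hat y_j-\vartheta v_j,\eta)=-e^{-\tau T}\int_\Omega\rho_j\bigl(\partial_ty_j(T)+\tau y_j(T)\bigr)\eta\,dx .
\]
By (1.4) and coercivity, $\|\hat y_j-\vartheta v_j\|_{H^1(\Omega)}=O(\tau^3e^{-\tau T})$. By (1.6), $\hat y_1=\hat y_2$ on $\partial\Omega$. Hence the trace of $v_1-v_2$ has an extension $e\in H^1(\Omega)$ of norm $O(\tau^6e^{-\tau T})$.

Define $\tilde u=v_2+e$ in $\Omega$ and $\tilde u=u_1$ in $\D\setminus\Omega$. Then $\tilde u-u_2\in H_0^1(\D)$. Since $v_2$ and $u_1$ have the same flux, $\langle-L_2\tilde u,\eta\rangle=\mathfrak a_2(e,\eta)$ for $\eta\in H^1_0(\D)$. Taking $\eta=\tilde u-u_2$ we get $\|\tilde u-u_2\|_{H^1(\D)}=O(\tau^8e^{-\tau T})$, and (2.1) follows.
\end{proof}

\subsection{Exponential solutions in the whole plane}

Let $\cC h=h*(\pi z)^{-1}$ be the Cauchy transform and $B=\partial\cC$ the Beurling transform. We use the following standard facts \cite{AIM}. One has $\db\cC h=h$, $\|B\|_{L^2}=1$, and $\|B\|_{L^p}\to1$ as $p\to2$. For $p>2$ the operator $\cC$ is bounded from $L^p(\D)$ to $L^\infty(\C)$ and compact from $L^p(\D)$ to $C(\overline\D)$.

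We first record a quantitative form of the Bers--Vekua similarity principle.

\begin{lemma}
Let $0\le\theta<1$ and $p>2$ satisfy $\theta\|B\|_{L^p}<1$, and let $e,f\in L^p(\D)$ be nonnegative. Suppose that $m\in H^1_{\rm loc}(\C)$ is holomorphic for $|z|>1$, tends to $c$ at infinity, and satisfies
\[
|\db m|\le\theta|\partial m|+e|m|+f\quad\text{in }\D .
\]
Then, with $C'=C'(\theta,p)$:

{\rm(i)} if $f=0$, then $m=ce^s$ with $\|s\|_{L^\infty}+\|\nabla s\|_{L^p}\le C'\|e\|_{L^p}$;

{\rm(ii)} if $c=0$, then $\|m\|_{L^\infty}\le C'\exp(C'\|e\|_{L^p})\|f\|_{L^p}$.
\end{lemma}

\begin{proof}
Write $\db m=\mu'\partial m+e'm+f'$, with measurable coefficients that vanish outside $\D$ and satisfy $|\mu'|\le\theta$, $|e'|\le e$, $|f'|\le f$. The operator $\Id-\mu'B$ is inverted by its Neumann series on both $L^2$ and $L^p$. The function $s=\cC(\Id-\mu'B)^{-1}e'$ obeys the bound in (i), vanishes at infinity, and solves $\db s-\mu'\partial s=e'$. Thus $\tilde m=e^{-s}m$ solves $\db\tilde m-\mu'\partial\tilde m=e^{-s}f'$. By Liouville's theorem $\tilde m=c+\cC\db\tilde m$. Therefore
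\[
m=e^s\bigl(c+\cC(\Id-\mu'B)^{-1}(e^{-s}f')\bigr),
\]
which gives both statements.
\end{proof}

Let $\varphi$ solve $L\varphi=0$ in $\D$ with $\varphi=1$ on $\partial\D$, and extend it by $1$. It is continuous, and $0<\varphi\le1$ by the maximum principle and Harnack's inequality. For $1/2<|z|<1$ it is harmonic and at least $\log(2|z|)/\log2$. Using reflection in $\partial\D$ we obtain
\begin{equation}
1/2\le\varphi\le1,\qquad|\nabla\varphi|\le C\qquad\text{in }G.\tag{2.2}
\end{equation}
Put
\[
r=\tau^{-1}\nabla\log\varphi .
\]
For $|x|\le7/8$ the function $\Phi_\tau(y)=\varphi(x+y/\tau)/\varphi(x)$ solves
\begin{equation}
\nabla\cdot\gamma(x+y/\tau)\nabla\Phi_\tau=\rho(x+y/\tau)\Phi_\tau .\tag{2.3}
\end{equation}
Harnack's inequality \cite[Theorem 8.20]{GT} gives $C^{-1}\le\Phi_\tau\le C$ for $|y|<4$. Meyers' estimate \cite{Me} then gives $\|\nabla\Phi_\tau\|_{L^q(|y|<2)}\le C$ for some $q=q(K)>2$. Together with (2.2) this shows that
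\begin{equation}
\sup_{x\in\C}\int_{|y|<2}|r(x+y/\tau)|^q\,dy\le C,\qquad \|r\|_{L^q(\C)}\le C .\tag{2.4}
\end{equation}
The second bound follows by integrating the first in $x$.

Let $J$ be the rotation by $\pi/2$. For $W=a+ib$ with $a,b$ real, define
\begin{equation}
\cD W=(\Id+\gamma)^{-1}J\bigl\{\nabla b+\tau br-J\gamma(\nabla a-\tau ar)\bigr\}.\tag{2.5}
\end{equation}
The equation $\cD W=0$ means that
\begin{equation}
\nabla(\varphi b)=J\gamma(\varphi\nabla a-a\nabla\varphi).\tag{2.6}
\end{equation}
Multiplication by $\varphi^{\pm1}\in W^{1,q}(\D)$ preserves $H^1(\D)$ and $H_0^1(\D)$, and $\nabla\cdot\gamma(\varphi\nabla a-a\nabla\varphi)=\varphi La$ in $\D$. So, for $a\in H^1(\D)$, equation (2.6) has a solution $b\in H^1(\D)$ exactly when $La=0$. In that case $\varphi b$ is unique up to an additive constant.

Regarding real vectors as complex numbers, we have $2\db W=\nabla a+J\nabla b$ and $2\overline{\partial W}=\nabla a-J\nabla b$. Hence
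\[
\cD W=\db W-Q\,\overline{\partial W}+VW,\qquad Q=(\Id-\gamma)(\Id+\gamma)^{-1}.
\]
Here $Q(z)$ and $V(z)$ are real-linear maps of $\C$. They satisfy $|Q|\le\theta=(K-1)/(K+1)$, $Q=0$ outside $\Omega$, and $|V|\le C\tau|r|$. Fix $p=p(K)\in\,]2,q[$ with $\theta\|B\|_{L^p}<1$. For $k\in\C$ we can write
\begin{equation}
e^{-kz}\cD(e^{kz}m)=\db m-Q_k\overline{\partial m}+V_km,\qquad|Q_k|\le\theta,\quad\|V_k\|_{L^p}\le C(\tau+|k|).\tag{2.7}
\end{equation}
The real-linear coefficients $Q_k\in L^\infty$ and $V_k\in L^p$ vanish outside $\D$ and depend smoothly on $k$.

\begin{proposition}
For $k,c\in\C$ there is a unique $W\in H^1_{\rm loc}(\C)$ such that $\cD W=0$ and $e^{-kz}W\to c$ at infinity. It has the form
\[
W=\cW(z,k)c=W_+(z,k)c+W_-(z,k)\bar c,\qquad|W_-|<|W_+|,
\]
and it is continuous in $z$ and smooth in $k$. For $|c|=1$, $z\in\D$ and $|k|\le3A\tau$,
\begin{equation}
e^{-CA\tau}\le|\cW(z,k)c|\le e^{CA\tau},\qquad\|\cW(\cdot,k)c\|_{H^1(\D)}\le e^{CA\tau}.\tag{2.8}
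\end{equation}
Define
\[
I(k)=\lim_{z\to\infty}\overline{ze^{-kz}W_-(z,k)},\qquad\cU(z,k)\ell=W_+\ell+\overline{W_-\ell}.
\]
Then $|I(k)|\le1$, and for fixed $z,\ell\in\C$ the function $U=\cU(z,\cdot)\ell$ satisfies
\begin{equation}
\partial_{\bar k}U=I(k)\,\overline U.\tag{2.9}
\end{equation}
\end{proposition}

\begin{proof}
We look for $W=e^{kz}(c+\cC h)$ with $h\in L^p(\D)$. By (2.7) the equation becomes
\[
h-Q_k\overline{Bh}+V_k\cC h=-V_kc .
\]
On the real Banach space $L^p(\D)$, the operator on the left is an invertible operator plus a compact one. Lemma 2.1(i) with $c=0$ shows that it is injective, and also gives the stated uniqueness. So it is invertible, and $h$ is real-linear in $c$ and smooth in $k$. Lemma 2.1(i) yields (2.8), and shows that $W$ has no zeros if $c\ne0$. Thus $|W_+|^2-|W_-|^2=\det\cW$ never vanishes. It is positive for large $|z|$, hence everywhere.

The functions $m_\pm=e^{-kz}W_\pm$ are holomorphic for $|z|>1$, with $m_+(\infty)=1$ and $m_-(\infty)=0$. Schwarz's lemma for $m_-/m_+$ gives $|I|\le1$.

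Write $k=k_1+ik_2$. Since $\cD$ is real-linear and independent of $k$, it annihilates
\[
W^*=\tfrac12\bigl(\partial_{k_1}\cW c+\partial_{k_2}\cW(ic)\bigr)=c\,\partial_{\bar k}W_++\bar c\,\partial_kW_- .
\]
At infinity, $e^{-kz}W^*=c\,\partial_{\bar k}m_++\bar c\,(zm_-+\partial_km_-)$ tends to $\overline{Ic}$. By uniqueness $W^*=\cW(\overline{Ic})$. Comparing the coefficients of $c$ and $\bar c$ gives $\partial_{\bar k}W_+=IW_-$ and $\partial_kW_-=\bar IW_+$. These imply (2.9).
\end{proof}

The real-linear maps $\cU(z,k)$ and $\cW(z,k)$ have the same singular values $|W_+|\pm|W_-|$. So upper and lower bounds for one hold for the other.

\subsection{Estimating the difference of the indicator functions}

The function $I(k)$, which also depends on $\tau$, is our indicator function. The next result says that the data determine it, up to an exponentially small error, on a disc of radius proportional to $\tau$. Put $U_j(z,k)=\cU_j(z,k)1$, so that
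\begin{equation}
\Re\bigl(\cW_j(z,k)c\bigr)=\Re\bigl(c\,U_j(z,k)\bigr).\tag{2.10}
\end{equation}

\begin{proposition}
Uniformly for $|k|\le3A\tau$, we have $|I_1(k)-I_2(k)|\le\cE$, and $|U_1(z,k)-U_2(z,k)|\le\cE$ for each fixed $z\in\D\setminus\overline\Omega$.
\end{proposition}

\begin{proof}
By (2.4), $\|\varphi_1\|_{H^1(\D)}\le C\tau$. The function $\varphi_1-\varphi_2$ is harmonic for $1/2<|z|<1$ and vanishes on $\partial\D$. Proposition 2.1 and reflection give $\|\varphi_1-\varphi_2\|_{C^1(\overline G)}\le\cE$. By (2.2) it follows that $|V_1-V_2|\le\cE$ in $G$.

Let $|c|=1$ and $W=\cW_1(\cdot,k)c=a_1+ib_1$. Let $a_2$ solve $L_2a_2=0$ in $\D$ with $a_2-a_1\in H_0^1(\D)$. By (2.1) and (2.8),
\begin{equation}
\|a_1-a_2\|_{H^1(\D\setminus\overline\Omega)}\le\cE.\tag{2.11}
\end{equation}
Choose $b_2$ by (2.6) for the second medium, so that $\varphi_2b_2-\varphi_1b_1$ has mean zero on $G$. Since $\gamma_1=\gamma_2=\Id$ in $G$, the gradient of this difference has norm at most $\cE$ in $L^2(G)$. By the inequalities of Poincar\'e and Sobolev, $\tilde W=a_2+ib_2$ satisfies $\|\tilde W-W\|_{L^p(G)}\le\cE$.

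Take a real $\eta\in C_0^\infty(\D)$ equal to $1$ for $|z|\le3/4$, and put $W'=\eta\tilde W+(1-\eta)W$. Then $\cD_2W'=0$ outside $G$, and in $G$
\[
\cD_2W'=(\db\eta)(\tilde W-W)+(1-\eta)(V_2-V_1)W .
\]
Hence $\|e^{-kz}\cD_2W'\|_{L^p}\le\cE$. The function $e^{-kz}(W'-\cW_2c)$ tends to zero at infinity, so (2.7) and Lemma 2.1(ii) give
\begin{equation}
\sup_{z\in\C}\bigl|e^{-kz}\bigl(W'(z)-\cW_2(z,k)c\bigr)\bigr|\le\cE.\tag{2.12}
\end{equation}
For $|z|\ge1$ we have $W'=\cW_1c$. Using $c=1$ and $c=i$, we see that the two functions $m_-$ differ there by at most $\cE$. Cauchy's formula gives the estimate for $I_1-I_2$.

Finally, $\Re W'-a_1=\eta(a_2-a_1)$, and $a_2-a_1$ is harmonic in $\D\setminus\overline\Omega$. The estimate for $U_1-U_2$ now follows from (2.10)--(2.12) and the mean value property.
\end{proof}

\subsection{The growth rate of the exponential solutions}

Let $w(z,\kappa)$, $|\kappa|>A$, be the solution of the eikonal equation $\gamma\nabla w\cdot\nabla w=\rho$ given by Lemma A.1. In this subsection gradients of complex functions are vectors in $\C^2$, and the dot product is bilinear.

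\begin{proposition}
Uniformly for $z\in\D$, $|c|=1$ and $2A\le|\kappa|\le3A$,
\begin{equation}
\lim_{\tau\to\infty}\frac1\tau\log|\cW(z,\tau\kappa)c|=\Re w(z,\kappa).\tag{2.13}
\end{equation}
\end{proposition}

\begin{proof}
Here the positive constants $c',C'$ may depend on the medium and on $A$, but not on $\tau$, $\kappa$ or $c$. All limits are uniform in $\kappa$. We use the notation
\[
[F]_\tau=\int_{|y|<1}\|F(\cdot+y/\tau)-F\|_{L^1(\C)}\,dy .
\]

\emph{Step 1: an algebraic solution.} Let $r'=r$ where $|r|\le2K$, and $r'=0$ elsewhere. If $|r|>2K$, then $\gamma r\cdot r-\rho\ge3K$. So Lemma A.2 and (2.4) give
\begin{equation}
\|r-r'\|_{L^1}\to0,\qquad[r']_\tau\to0,\qquad\gamma r'\cdot r'\to\rho\ \text{ in measure}.\tag{2.14}
\end{equation}
Put $\xi_\pm=\nabla w\pm r'$, and define
\[
\beta_0=\frac{\gamma\xi_-\cdot\overline{\xi_-}}{\xi_+\cdot J\overline{\xi_-}}\quad\text{in }\Omega,\qquad\beta_0=-i\quad\text{outside }\Omega .
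\]
In $\Omega$ the imaginary part of the denominator equals $2\Jac w\ge c'$. The numerator is at least $K^{-1}|\nabla\Im w|^2\ge c'$. Since $\xi_\pm$ are bounded,
\begin{equation}
|\beta_0|\le C',\qquad\Im\beta_0\le-c'.\tag{2.15}
\end{equation}
Let $Z_0=\beta_0\xi_+-J\gamma\xi_-$. In $\Omega$ we have
\[
Z_0\cdot J\overline{\xi_-}=0,\qquad Z_0\cdot J\xi_+=-\gamma\xi_-\cdot\xi_+=\gamma r'\cdot r'-\rho .
\]
The determinant of this linear system for $Z_0$ has modulus $|\xi_+\cdot J\overline{\xi_-}|\ge c'$. Hence $|Z_0|\le C'|\gamma r'\cdot r'-\rho|$ in $\Omega$. Outside $\overline\Omega$ the function $w$ is holomorphic, so $J\nabla w=-i\nabla w$ and $|Z_0|\le2|r'|$. As $\rho=0$ there, (2.14) shows that $Z_0\to0$ in measure on $\C$.

\emph{Step 2: smoothing.} In $\Omega$, $\beta_0$ is a smooth function of $(\gamma,\nabla w,r')$, and these arguments stay in a fixed compact subset of its domain. Therefore
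\[
[\beta_0]_\tau\le C'\bigl([\gamma]_\tau+[1_\Omega]_\tau+[1_\Omega\nabla w]_\tau+[r']_\tau\bigr)\to0 .
\]
We have used (2.14), the continuity of translations in $L^1$, and the uniform piecewise H\"older bound on $\nabla w$. Let $\beta$ be the convolution of $\beta_0$ with a standard nonnegative mollifier of radius $1/\tau$. Then $\beta$ also satisfies (2.15), and $\beta=-i$ for $|z|\ge3/4$. The functions $\beta-\beta_0$ and $\tau^{-1}\nabla\beta$ are bounded, and their $L^1$ norms are at most $C'[\beta_0]_\tau$. It follows that
\[
Z=\tau^{-1}\nabla\beta+\beta(\nabla w+r)-J\gamma(\nabla w-r)
\]
tends to zero in measure. It vanishes outside $\D$ and is bounded in $L^q$ by (2.4). Hence
\begin{equation}
\|Z\|_{L^{p_1}}\to0\qquad\text{for every }p_1<q.\tag{2.16}
\end{equation}

\emph{Step 3: comparison with the exact solution.} Consider the real-linear map
\[
\cW^0(z)\omega=\Re(e^{\tau w}\omega)+i\Re(\beta e^{\tau w}\omega).
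\]
Its determinant is $-|e^{\tau w}|^2\Im\beta>0$, and both of its singular values lie between $c'|e^{\tau w}|$ and $C'|e^{\tau w}|$. Define $\omega\in H^1_{\rm loc}(\C)$ by $\cW(z,\tau\kappa)c=\cW^0(z)\omega(z)$. For $|z|>1$ the map $\cW^0$ is multiplication by $e^{\tau w}$. So $\omega$ is holomorphic there and tends to $c$ at infinity.

Let $\Xi=\cW^0D\omega$, where $D\omega$ is the real Jacobi matrix of $\omega$. The rows of $\Xi$ are $\Xi_1=\Re(e^{\tau w}\nabla\omega)$ and $\Xi_2=\Re(\beta e^{\tau w}\nabla\omega)$. Substituting into (2.5), we find that $\cD(\cW^0\omega)=0$ reads
\[
\Xi_2=J\gamma\,\Xi_1+Y,\qquad Y=-\tau\Re(e^{\tau w}\omega Z).
\]
Thus $\det\Xi\ge K^{-1}|\Xi_1|^2-|\Xi_1||Y|$, and so $|\Xi|^2\le C_1\det\Xi+C_2|Y|^2$ with $C_1,C_2>0$ depending only on $K$. The bounds on $\cW^0$ turn this into
\[
|\partial\omega|^2+|\db\omega|^2\le\delta(z)\bigl(|\partial\omega|^2-|\db\omega|^2\bigr)+C'\tau^2|Z|^2|\omega|^2,\qquad0<\delta(z)\le C' .
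\]
Hence $|\db\omega|\le\theta_1|\partial\omega|+C'\tau|Z||\omega|$, with $\theta_1<1$ independent of $\tau$, $\kappa$ and $c$. Choose $p_1\in\,]2,q[$ with $\theta_1\|B\|_{L^{p_1}}<1$. Lemma 2.1(i) and (2.16) give $\sup\bigl|\log|\omega|\bigr|=o(\tau)$, which proves (2.13).
\end{proof}

\noindent{\bf Remark 2.1.} The proof does not differentiate $\gamma$, $\rho$ or $\nabla w$, and it needs no rate in (2.16). This is possible because, as in the enclosure method, we ask only for the exponential rate.

\subsection{Proof of Theorem 1.1}

By Lemma A.1,
\begin{equation}
w_j(z,\kappa)=\kappa\chi_j(z)+\kappa^{-1}F_j(z,\kappa^{-2}),\tag{2.17}
\end{equation}
where $\chi_j$ is an isothermal coordinate for $g_j$ and $F_j(z,\cdot)$ is holomorphic in the disc of radius $A^{-2}$. The constant in $\cE$ is increased only finitely many times. So there is $C_0=C_0(K)$ such that, if
\begin{equation}
T>C_0A,\tag{2.18}
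\end{equation}
then each occurrence of $\cE$ below, divided by the lower bound in (2.8), tends to zero. We assume (2.18). After the dilation is undone, this condition defines $T_0$ and takes the form (1.5).

\emph{Step 1: the map $\Psi$.} Let $z\in\D\setminus\overline\Omega$. By Proposition 2.3 and (2.8), $U_2(z,k)/U_1(z,k)\to1$ uniformly for $|k|\le3A\tau$. Then (2.13) gives $\Re w_1(z,\kappa)=\Re w_2(z,\kappa)$ for $2A\le|\kappa|\le3A$. So the holomorphic function $w_1(z,\cdot)-w_2(z,\cdot)$ is constant, and (2.17) gives $\chi_1(z)=\chi_2(z)$. Both $\chi_j$ are holomorphic in $\C\setminus\overline\Omega$, and each component of this set meets $\D$. Hence
\[
\Psi=\chi_2^{-1}\circ\chi_1
\]
is a bi-Lipschitz homeomorphism of $\C$ equal to the identity on $\C\setminus\Omega$. In particular $\Psi(\Omega)=\Omega$.

\emph{Step 2: a maximum principle inside the disc.} Fix $z\in\Omega$. Put $z'=\Psi(z)$, $R=3A\tau$ and $U(k)=U_1(z,k)$. We first correct $U$ to an exact solution of the equation (2.9) of the second medium. For this we solve
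\[
\partial_{\bar k}E=I_2\overline E+(I_1-I_2)\overline U\qquad\text{for }|k|<R .
\]
In the variable $k/R$ we look for $E=\cC h$ with $h\in L^p(\D)$. The equation for $h$ is
\[
h-RI_2\overline{\cC h}=R(I_1-I_2)\overline U .
\]
It is solvable by the Fredholm alternative and Lemma 2.1. Since $|I_2|\le1$, Lemma 2.1(ii), (2.8) and Proposition 2.3 give $\sup|E|\le\cE$. The function $\tilde U=U-E$ satisfies $\partial_{\bar k}\tilde U=I_2\overline{\tilde U}$ for $|k|<R$, and $\tilde U/U\to1$ uniformly for $|k|\le R$.

Now define
\[
\ell(k)=\cU_2(z',k)^{-1}\tilde U(k),\qquad|k|\le R .
\]
This function is continuous on the closed disc and belongs to $W^{1,p}$. Both $\tilde U$ and the functions $\cU_2(z',\cdot)\ell_0$ with constant $\ell_0$ solve the same real-linear equation. So the product rule leaves
\[
W_+\,\partial_{\bar k}\ell+\overline{W_-}\;\overline{\partial_k\ell}=0,
\]
where $W_\pm=W_\pm(z',k)$ belong to the second medium. For fixed $\tau$, the maximum of $|W_-/W_+|$ over $|k|\le R$ is less than $1$. Thus $\ell$ is quasiregular. A quasiregular map is constant or open, by Stoilow's factorization theorem \cite[Section 5.5]{AIM}. Consequently
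\begin{equation}
\max_{|k|=2A\tau}|\ell(k)|\le\max_{|k|=3A\tau}|\ell(k)|.\tag{2.19}
\end{equation}
By Proposition 2.4 for the two media, $\tau^{-1}\log|\ell(\tau\kappa)|$ converges uniformly for $2A\le|\kappa|\le3A$ to
\[
H(\kappa)=\Re\bigl(w_1(z,\kappa)-w_2(z',\kappa)\bigr).
\]
Therefore
\begin{equation}
\max_{|\kappa|=2A}H\le\max_{|\kappa|=3A}H.\tag{2.20}
\end{equation}

\emph{Step 3: a maximum principle outside the disc.} Since $\chi_1(z)=\chi_2(z')$, formula (2.17) shows that $w_1(z,\cdot)-w_2(z',\cdot)$ is holomorphic on $\{|\kappa|>A\}\cup\{\infty\}$ and vanishes at $\infty$. So the maximum of $H$ over $\{|\kappa|\ge2A\}\cup\{\infty\}$ is attained on $|\kappa|=2A$. By (2.20) it is also attained at an interior point. Hence $H$ is constant, and
\[
w_1(z,\kappa)=w_2(\Psi(z),\kappa)\qquad\text{for all }z\in\Omega,\ |\kappa|>A .
\]

Both $g_1$ and $\Psi^*g_2$ are conformal to $\chi_1^*|dz|^2$. So $\Psi^*g_2=s\,g_1$ for a positive function $s$. The eikonal equations say that $g_j^{-1}\nabla w_j\cdot\nabla w_j=1$ in $\Omega$. Pulling back the second one by $\Psi$ gives $s^{-1}g_1^{-1}\nabla w_1\cdot\nabla w_1=1$. Thus $s=1$ almost everywhere. \hfill$\Box$

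\medskip
\noindent{\bf Remark 2.2.} For $|\kappa|\le A$ we have no solution of the eikonal equation and no asymptotic formula. The distortion of $\ell$ there may be exponentially large in $\tau$. Inequality (2.19) holds whatever the distortion is. This is why no assumption on geodesics is needed.

\subsection{Proof of Corollaries}

In Corollary 1.1 the metrics are $g_j=c_j^{-2}\Id$. By the last part of Lemma A.1, $\chi_1$ and $\chi_2$ are the identity. Hence so is $\Psi$, and $c_1=c_2$. The bound on $T$ follows from (2.18) and the bound on $A$ in the same lemma.

In Corollary 1.2 we have $\rho_j\gamma_j^{-1}=g_j$, and (1.1) holds with $K$ depending only on $M$. Theorem 1.1 with $\cP_j=\{\Omega\}$ gives the isometry. Changing variables by $\Psi$ in the weak form of (1.2) shows that the response operators agree on every time interval. \hfill$\Box$

\section{Conclusion}

Inputs that make the outer boundary transparent, combined with the truncated Laplace transform, give more than the distance to an obstacle. In the plane they determine the whole travel time metric in finite time, for every positive H\"older exponent, and without unique continuation for the wave equation.

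H\"older continuity was used only in Lemma A.1, where the Beurling transform has to act on an algebra of bounded functions. For this reason the proof does not cover arbitrary bounded measurable metrics. It also does not address the optimal observation time, data on part of the boundary, or the separate determination of $\rho$ and $\gamma$ when both are unknown.

\section{Appendix}

We prove here the two lemmas used in Section 2.4. The normalization and the extension of the coefficients are those of Section 2.

Put $\alpha'=\alpha/2$. Let $X$ be the Banach algebra of functions on $\Omega$ that belong to $C^{\alpha'}(\Omega_n)$ for every $n$, extended by zero to $\C$. We use two results of Mateu, Orobitg and Verdera \cite{MOV}.

\begin{itemize}
\item[(a)] (Main Lemma.) Let $D$ be a bounded domain with $C^{1,\alpha'}$ boundary. Then $h\mapsto B(1_Dh)$ is bounded from $C^{\alpha'}(D)$ to $C^{\alpha'}(D)$ and to $C^{\alpha'}(\C\setminus\overline D)$.
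\item[(b)] (Theorem and Corollary 2.) Let $\mu$ be of class $C^\alpha$ on each of finitely many disjoint bounded $C^{1,\alpha}$ domains, which may touch. Let $\mu$ vanish elsewhere, and let $\|\mu\|_{L^\infty}<1$. Then the quasiconformal solution $\chi=z+O(1/z)$ of $\db\chi=\mu\partial\chi$ is bi-Lipschitz, and $\nabla\chi$ is of class $C^{\alpha'}$ on each of the domains.
\end{itemize}

\begin{lemAone}
There is $A=A(\cP,\alpha,K,M)\ge1$ such that every medium in $\mathcal A(\cP,\alpha,K,M)$ admits a function
\[
w(z,\kappa)=\kappa\chi(z)+\kappa^{-1}F(z,\kappa^{-2}),\qquad z\in\C,\ |\kappa|>A,
\]
with the following properties.

{\rm(i)} The map $\chi$ is a bi-Lipschitz homeomorphism of $\C$, holomorphic outside $\overline\Omega$, and $g$ is conformal to $\chi^*|dz|^2$. For each $z$, the function $F(z,\cdot)$ is holomorphic in the disc of radius $A^{-2}$.

{\rm(ii)} The function $w(\cdot,\kappa)$ is Lipschitz and is holomorphic outside $\overline\Omega$. It satisfies $w-\kappa z\to0$ at infinity, and $\gamma\nabla w\cdot\nabla w=\rho$ almost everywhere.

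{\rm(iii)} Locally uniformly in $\kappa$, the gradient $\nabla w$ is bounded in $L^\infty(\C)$, its restriction to $\Omega$ is bounded in $X$, and $\Jac w=|\partial w|^2-|\db w|^2$ has a positive lower bound on $\Omega$.

If only scalar $\gamma$ are considered, then $\chi(z)=z$ and one can take $A\le C'(\cP,\alpha)(1+M^{1/2})$.
\end{lemAone}

\begin{proof}
Write $g=\lambda|dz+\mu\,d\bar z|^2$ with $\lambda>0$ and $|\mu|<1$, and extend $\mu$ by zero. Let $\chi$ be given by (b). Then $d=(1-|\mu|^2)\partial\chi$, restricted to $\Omega$, is an invertible element of $X$. By (a), $B$ is bounded from $X$ to $L^\infty(\C)$ and, after restriction to $\Omega$, from $X$ to $X$.

We claim that $\Id-\mu B$ is invertible on $X$. It is injective, because it is so on $L^2$. Given $f\in X$, put
\[
v=\bigl(\cC((f/\bar d)\circ\chi^{-1})\bigr)\circ\chi .
\]
The chain rule gives $\db v-\mu\partial v=f$. By (b) the domains $\chi(\Omega_n)$ have $C^{1,\alpha'}$ boundaries, so (a) shows that $\db v\in X$. Since $v$ vanishes at infinity, $\partial v=B\db v$. Hence $(\Id-\mu B)\db v=f$, and the claim is proved.

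In $\Omega$ the equation $g^{-1}\nabla w\cdot\nabla w=1$ reads
\begin{equation}
(\partial w-\bar\mu\db w)(\db w-\mu\partial w)=\sigma,\qquad\sigma=\tfrac14\lambda(1-|\mu|^2)^2.\tag{A.1}
\end{equation}
Put $\varepsilon=\kappa^{-2}$ and $S=(B-\bar\mu)(\Id-\mu B)^{-1}$. We look for $F=\cC(\Id-\mu B)^{-1}h$ with $h\in X$. The two factors in (A.1) are then $\kappa(d+\varepsilon Sh)$ and $\kappa\varepsilon h$. So (A.1) becomes
\begin{equation}
h=\sigma/d-\varepsilon d^{-1}h\,Sh.\tag{A.2}
\end{equation}
Choose $M_1\ge\|\sigma/d\|_X$ and $M_2\ge\|1/d\|_X(1+\|S\|)$, and put $A=1+(8M_1M_2)^{1/2}$. For $|\varepsilon|<A^{-2}$ the right-hand side of (A.2) maps the ball $\|h\|_X\le2M_1$ into itself with Lipschitz constant $1/2$. The iterates starting from $0$ are polynomials in $\varepsilon$ and converge uniformly. So the fixed point is holomorphic in $\varepsilon$.

Moreover, $|\varepsilon Sh|\le|d|/4$ and $|\varepsilon h|\le|d|/4$ in $\Omega$. Therefore
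\[
(1-|\mu|^2)\Jac w=|\partial w-\bar\mu\db w|^2-|\db w-\mu\partial w|^2\ge\tfrac12|\kappa d|^2 .
\]
This proves (i)--(iii).

It remains to choose $M_1$ and $M_2$ uniformly. The metrics with $g\ge K^{-2}\Id$ and $\|g\|_{C^\alpha(\Omega_n)}\le M$ form a compact set in the topology of $X$. On this set $\mu$, $\sigma$, $(\Id-\mu B)^{-1}$ and $\partial\chi=1+B(\Id-\mu B)^{-1}\mu$ depend continuously on $g$. Hence so do $S$ and $1/d$, and all these quantities are bounded on it. For scalar $\gamma$ we have $\mu=0$, $d=1$, $S=B$ and $\sigma=\lambda/4$, which gives the last statement.
\end{proof}

The second lemma says that $\tau^{-1}\log\varphi$ almost solves the real eikonal equation, and that its gradient does not oscillate at the scale $1/\tau$. It needs only (1.1). We use the classical representation theorem \cite{CL}: every positive solution of $\Delta\Phi=\Phi$ in $\R^2$ has the form $\int e^{v\cdot y}\,d\mathfrak m(v)$, with $\mathfrak m$ a finite positive measure on the unit circle.

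\begin{lemAtwo}
As $\tau\to\infty$, we have $\|\gamma r\cdot r-\rho\|_{L^1(\C)}+[r]_\tau\to0$.
\end{lemAtwo}

\begin{proof}
Define
\begin{align*}
\delta_\tau(x)&=\int_{|y|<1}(\rho-\gamma r\cdot r)(x+y/\tau)\,dy,\\
\epsilon_\tau(x)&=\int_{|y|<1}|\rho-\gamma r\cdot r|(x+y/\tau)\,dy\\
&\quad+\int_{|y|<1}\int_{|y'|<1}\bigl|r(x+(y+y')/\tau)-r(x+y/\tau)\bigr|\,dy'\,dy .
\end{align*}
By (2.4) these functions are uniformly bounded, and they vanish for $|x|>1+2/\tau$. By Fubini's theorem the assertion is equivalent to $\int\epsilon_\tau\,dx\to0$.

Let $\eta$ be the cutoff function from the proof of Proposition 2.3. Testing $L\varphi=0$ with $\eta/\varphi$ gives
\[
\int(\rho-\gamma r\cdot r)\eta\,dx=-\tau^{-1}\int\gamma r\cdot\nabla\eta\,dx .
\]
In $G$ we have $\rho=0$ and $|r|\le C/\tau$. It follows that
\begin{equation}
\int\delta_\tau\,dx=\pi\int(\rho-\gamma r\cdot r)\,dx\to0.\tag{A.3}
\end{equation}

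Let $x\in\D$ be a Lebesgue point of $\rho$ and $\gamma$, and consider the solutions $\Phi_\tau$ of (2.3). The estimates of Harnack and Meyers apply on every fixed disc. So each sequence $\tau\to\infty$ has a subsequence along which $\Phi_\tau$ converges, locally uniformly and weakly in $H^1_{\rm loc}$, to a positive solution of
\[
\nabla\cdot\gamma(x)\nabla\Phi=\rho(x)\Phi\qquad\text{in }\R^2 .
\]
The coefficients of (2.3) converge boundedly and in $L^1_{\rm loc}$. Hence Caccioppoli's inequality for $\Phi_\tau-\Phi$ shows that the convergence in $H^1_{\rm loc}$ is strong. Thus $r(x+\cdot/\tau)\to\nabla\log\Phi$ in $L^2_{\rm loc}$.

After a linear change of variables, the representation theorem gives $\Phi(y)=\int e^{v\cdot y}\,d\mathfrak m(v)$ with $\mathfrak m$ carried by the ellipse $\gamma(x)v\cdot v=\rho(x)$. If $\rho(x)=0$, the ellipse is a point and this is Liouville's theorem. So $\nabla\log\Phi(y)$ is the barycentre of a probability measure equivalent to $\mathfrak m$. By strict convexity there are two possibilities. Either $\gamma(x)\nabla\log\Phi\cdot\nabla\log\Phi<\rho(x)$ everywhere, or $\nabla\log\Phi$ is a constant vector on the ellipse. Along the subsequence, $\delta_\tau(x)$ has a positive limit in the first case, and $\epsilon_\tau(x)\to0$ in the second.

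We conclude that, for almost every $x$, one has $\liminf\delta_\tau(x)\ge0$, and $\epsilon_\tau(x)\to0$ along any sequence for which $\delta_\tau(x)\to0$. By the first fact and dominated convergence, the negative part of $\delta_\tau$ tends to zero in $L^1$. By (A.3), so does $\delta_\tau$. Hence every sequence $\tau\to\infty$ has a subsequence along which $\delta_\tau\to0$ almost everywhere. Along it $\epsilon_\tau\to0$ almost everywhere, and therefore in $L^1$. This proves the lemma.
\end{proof}

\end{document}
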